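\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate,color,framed}
\definecolor{shadecolor}{gray}{0.85}
\usepackage{hyperref}
\allowdisplaybreaks[1]
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{ass}[thm]{Assumption}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lmm}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newcommand{\Zd}{\mathbb{Z}^d}
\newcommand{\mP}{\mathbb{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\pc}{p_\mathrm{c}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tS}{\tilde S}
\newcommand{\vno}{\varnothing}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\ind}[1]{\mathbf{1}_{\{#1\}}}

\title{Mean-field critical behavior of the spread-out\\ loop $O(n)$ model above four dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The loop $O(n)$ model is a gas of vertex-disjoint cycles with weight $n$ per
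cycle. Its mean-field behavior in high dimensions is known for $n=0$, where it
is self-avoiding walk, and for $n<0$. In both cases the associated walk is
repulsive. For $n>0$, where the model is a probability measure, the loops induce
an attraction, and repulsion is lost.

In this paper, we determine the critical behavior for every real $n>0$ on the
sufficiently spread-out lattice in all dimensions $d>4$. The infinite-volume
limit exists up to and at the critical point, and $\gamma=1$, $\nu=1/2$,
$\eta=0$. Two points at distance $r$ lie on the same critical loop with
probability of order $r^{4-2d}$. The critical point is strictly increasing in
$n$. The proof is a lace expansion with a bootstrap argument that runs in all
finite domains at once. The attraction towards a set is bounded in terms of the
random-walk hitting distribution of that set.
\end{abstract}

\tableofcontents

\section{Background}
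The loop $O(n)$ model was introduced by Domany, Mukamel, Nienhuis and Schwimmer
\cite{dmns81} as a graphical simplification of the spin $O(n)$ model. It is
defined for all real $n\ge0$ and is expected to share its critical exponents
with the spin model when $n$ is an integer. Most rigorous work concerns the
hexagonal lattice; see \cite{ps19}. Much less is known in higher dimensions.
Taggi \cite{t18} proved that, for $n>0$, loops remain exponentially small
beyond the critical point of self-avoiding walk, and asked whether the threshold
is strictly increasing in $n$. Betz and Taggi \cite{bt19} studied a walk among
the cycles of a lattice permutation at small edge weight. In the opposite
regime, reflection positivity gives macroscopic loops in several related models
\cite{ktw26,qt23}. These results do not describe the critical point.

Above four dimensions the critical behavior should be that of random walk. The
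main tool for such statements is the lace expansion of Brydges and Spencer
\cite{bs85}. It settles the case $n=0$ \cite{hhs03,hs92}, and it applies to the
Ising model \cite{s07,s22} and to the one- and two-component $|\varphi|^4$ models
\cite{bhh21}. Duminil-Copin, Markar, Panis and Slade \cite{dmps26} recently gave
another approach, which also covers the spread-out XY model. The work closest to
ours is by Helmuth \cite{h16}. He proved mean-field behavior of the
nearest-neighbor model in high dimensions for $n<0$, where the loop weights are
signed but the associated walk is repulsive.

Each of these proofs uses repulsion or a correlation inequality, typically to
say that deleting part of the graph does not increase the two-point function.
This is false for the loop $O(n)$ model with $n>0$. Deleting vertices suppresses
nearby loops and leaves more room for the walk. Self-avoiding walks with a weak
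nearest-neighbor attraction were treated by Ueltschi \cite{u02} and by Hammond
and Helmuth \cite{hh19}. Here the attraction is a many-body interaction of
infinite range, and it is carried by loops that become critical together with
the walk.

In this paper, we prove mean-field behavior of the spread-out loop $O(n)$ model
for all $n>0$ and $d>4$, and we answer the spread-out version of Taggi's
question. In place of monotonicity in the domain, we prove a bound on the
positive part of the Laplacian of the two-point function, uniformly over all
finite domains. The expansion itself is the memory expansion of van der Hofstad
and Holmes \cite{hh12}. Its analysis in $x$-space follows \cite{hhs03}, with a
convolution-algebra argument of the kind used by Bolthausen, van der Hofstad and
Kozma \cite{bhk18}. The new ingredients are the uniform bootstrap and the bound
on the attraction in Lemma~\ref{lmm:pot} and Proposition~\ref{prp:screen}. We do
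not treat the nearest-neighbor model, and we prove nothing above the critical
point.

Section~\ref{s:def} defines the model and collects the random-walk estimates.
The results are stated in Section~\ref{s:main}. Section~\ref{s:proof} proves the
uniform bound, and Section~\ref{s:appl} derives the critical behavior from it.

\section{Definition}\label{s:def}
Throughout, $d>4$ and $o$ is the origin of $\Zd$. The implicit constants in
$\lesssim$, $\asymp$ and $O(\cdot)$, and the constants $c,C>0$, depend only on
$d$. We write $*$ for convolution, $\delta$ for the Kronecker delta at $o$, and
$(f,g)=\sum_xf(x)g(x)$.

\subsection{The loop $O(n)$ model}
For an integer $L\ge1$ and a real $n\ge0$, let
\begin{align}
\eps=(2L+1)^{-d},&&D(x)=\eps\ind{\|x\|_\infty\le L},&&\theta=(1+n)\eps.
\end{align}
Distinct vertices $x,y$ are adjacent if $D(y-x)>0$. A loop is an unrooted,
unoriented cycle with at least three edges. For $p>0$ and finite
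$\Lambda\subset\Zd$, let
\begin{align}
Z_\Lambda=\sum_\kappa n^{\#\text{loops of }\kappa}\,
 (p\eps)^{\#\text{edges of }\kappa},
\end{align}
where $\kappa$ runs over collections of vertex-disjoint loops in $\Lambda$. Let
$\mP_\Lambda$ be the corresponding probability measure. We write
$x\leftrightarrow y$ if $x$ and $y$ lie on the same loop. The two-point function
is the sum over self-avoiding walks in $\Lambda$
\begin{align}
G_\Lambda(x,y)=\sum_{\omega:x\to y}(p\eps)^{|\omega|}\,
 \frac{Z_{\Lambda\setminus\{\omega_0,\dots,\omega_{|\omega|}\}}}{Z_\Lambda},
\end{align}
and the critical point is
\begin{align}
\pc=\pc(n)=\inf\Big\{p>0:\sup_{\Lambda,x}\sum_yG_\Lambda(x,y)=\infty\Big\}.
\end{align}

\subsection{The walk representation}
We label domains by their complements. A set $A\subset\Zd$ is cofinite if
$\Lambda=A^\mathrm{c}$ is finite. For such $A$, let
$q_A(y)=Z_{\Lambda\setminus\{y\}}/Z_\Lambda\le1$ for $y\notin A$, and $q_A(y)=0$
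for $y\in A$. For $y\notin A$, this is the probability that no loop visits $y$.

From now on, a walk is any sequence $\eta=(\eta_0,\dots,\eta_k)$ with
$D(\eta_t-\eta_{t-1})>0$, and $|\eta|=k$. We write $\eta_*=\eta_k$, and $\eta^-$
for $\eta$ without its last step. When $\eta$ is used as a set, it means
$\{\eta_1,\dots,\eta_k\}$, \emph{without the starting point}. Define
\begin{align}
w_A(\eta)=\prod_{t=1}^{|\eta|}pD(\eta_t-\eta_{t-1})\,
 q_{A\cup\{\eta_1,\dots,\eta_{t-1}\}}(\eta_t),&&
g_A(x,y)=\sum_{\substack{\eta:x\to y\\|\eta|\ge1}}w_A(\eta),
\end{align}
and $\bar g_A(x,y)=\delta_{x,y}+g_A(x,y)$. The weight vanishes unless
$\eta_1,\dots,\eta_k$ are distinct and outside $A$. In particular, $g_A(x,\cdot)$
is finitely supported and vanishes on $A$. For a concatenation, we have the
Markov property
\begin{align}\label{markov}
w_A(\eta\circ\xi)=w_A(\eta)\,w_{A\cup\eta}(\xi).
\end{align}
The ratios of partition functions telescope, so that
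\begin{align}\label{Gg}
G_\Lambda(x,y)=q_A(x)\,\bar g_{A\cup\{x\}}(x,y),&&
g_A(x,y)=\sum_{x'}pD(x'-x)\,G_\Lambda(x',y).
\end{align}
Hence $\pc=\inf\{p:\bar\chi(p)=\infty\}$, where
\begin{align}
\bar\chi(p)=\sup_{A\text{ cofinite}}\,\sup_x\sum_y\bar g_A(x,y).
\end{align}
Finally, summing over the loop through $y\notin A$ gives
\begin{align}\label{loop}
\frac1{q_A(y)}=1+n\ell_A(y),&&
\ell_A(y)=\frac12\sum_{\substack{\eta:\eta_0=y\\|\eta|\ge2}}
 w_{A\cup\{y\}}(\eta)\,pD(y-\eta_*).
\end{align}
Only strictly smaller domains appear in $\ell_A$. We will use this several times
to argue by induction on $|A^\mathrm{c}|$.

\subsection{Random-walk estimates}
Let $\sigma^2=\sum_x|x|^2D(x)\asymp L^2$, and define
\begin{align}
S=\sum_{j=0}^\infty D^{*j},&&\tS=D*S=S-\delta,&&\cL f=f-D*f.
\end{align}
It is classical \cite[Theorem~4.3.1]{ll10} that
\begin{align}\label{Sasy}
S(x)\sim\frac{a_d}{\sigma^2}|x|^{2-d}\quad(|x|\uparrow\infty),&&
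a_d=\tfrac d2\,\Gamma(\tfrac d2-1)\,\pi^{-d/2}.
\end{align}
For bounds that are uniform in $L$, we use
\begin{align}
\br x=1\vee\frac{|x|}L,&&f_a(x)=\eps\br x^{-a},&&
u=\frac{S\tS}\eps,&&\psi=\delta+f_{d+1}.
\end{align}

\begin{shaded}
\begin{lmm}\label{lmm:rw}
We have $\tS\asymp f_{d-2}$, and
$\sum_{i\ge j}D^{*i}(x)\lesssim\eps j^{1-d/2}$ for $j\ge1$. The finite
differences of $S'=D^{*6}*S$ of order $r\le3$ obey
$|\nabla^rS'|\lesssim L^{-r}f_{d-2+r}$.
\end{lmm}
\end{shaded}

\begin{proof}
The function $D^{*j}$ is a product of $d$ copies of $\phi_j$, the law of a sum of
$j$ uniform variables on $\{-L,\dots,L\}$. Put $l=L\sqrt j$. The bound
$|\hat\phi_1(t)|\le(1+cL^2t^2)^{-1/2}$ on $[-\pi,\pi]$ gives
$\|\phi_j\|_\infty\lesssim l^{-1}$, and $\|\nabla^4\phi_j\|_\infty\lesssim l^{-5}$
for $j\ge6$. Splitting the sum into halves and using Hoeffding's inequality, we
get $\phi_j(x)\lesssim l^{-1}e^{-c|x|/l}$. Newton interpolation gives, for every
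integer $m\ge1$,
\[
|\nabla^r\phi_j(x)|\lesssim m^{-r}\max_{0\le y\le3m}\phi_j(x+y)
 +m^{4-r}\|\nabla^4\phi_j\|_\infty.
\]
We optimize over $m\lesssim l$; when $m=1$, the first term alone is a bound. This
yields $|\nabla^r\phi_j(x)|\lesssim l^{-1-r}e^{-c|x|/l}$ for $r\le3$ and $j\ge6$.
Summing over $j$ proves the upper bounds. Since $\phi_j$ is symmetric and
unimodal, Chebyshev's inequality and $\|\phi_j\|_\infty\lesssim l^{-1}$ give
$\phi_j(x)\gtrsim l^{-1}$ for $|x|\le cl$. Summing over $j\ge C\br x^2$ proves the
lower bound.
\end{proof}

In particular, $u\asymp\delta+f_{2d-4}\lesssim\psi$. We use the convolution bounds
of \cite[Proposition~1.7]{hhs03} in the form \cite[Lemma~3.2(i)]{cs15}:
$f_a*f_b\lesssim f_b$ for fixed $a>d$ and $a\ge b>0$, and
$f_{d-2}*f_{d-2}\lesssim f_{d-4}$. They imply
\begin{align}\label{conv}
S*\tS\lesssim\eps,&&u*u\lesssim u,&&\psi*\psi\lesssim\psi,&&
\psi*S\lesssim S,&&\psi*\tS\lesssim\tS.
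\end{align}
The next bound is an instance of the elimination of degree-four vertices in
\cite[Section~5.1]{s22}.

\begin{shaded}
\begin{lmm}\label{lmm:three}
For all $x,y,v$,
\begin{align}\label{three}
\sum_z\tS(z-x)\,u(z-y)\,S(z-v)\lesssim\tS(x-y)\,S(y-v).
\end{align}
\end{lmm}
\end{shaded}

\begin{proof}
One of $|z-x|$ and $|z-y|$ is at least $|x-y|/2$. Therefore
\[
\tS(z-x)\tS(z-y)\lesssim\tS(x-y)\big(\tS(z-x)+\tS(z-y)\big)\lesssim\eps\tS(x-y).
\]
Substitute $u\asymp\delta+\tS^2/\eps$ and $S=\delta+\tS$. The terms containing a
$\delta$ are bounded directly or by the above display. In the remaining term,
apply the first inequality of the display to both $\tS(z-x)\tS(z-y)$ and
$\tS(z-y)\tS(z-v)$, and use $\tS*\tS\lesssim\eps$.
\end{proof}

We also need a deconvolution estimate; compare \cite{bhk18,ls23}.

\begin{shaded}
\begin{lmm}\label{lmm:dec}
Let $F$ be invariant under reflections and permutations of the coordinates, with
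$|F|\le f_{d+4}$. Then $F=(\sum_xF(x))\,\delta+\cL k$ for some $k$ with
$|k|\lesssim\psi$.
\end{lmm}
\end{shaded}

\begin{proof}
Let $\alpha=\sum_xF(x)$ and $\beta=-\sigma^{-2}\sum_x|x|^2F(x)$. Both are $O(1)$.
By symmetry, $F'=F-\alpha\delta-\beta\cL\delta$ annihilates all polynomials of
degree at most two, and $|F'|\lesssim\delta+f_{d+4}$. We take
$k=\beta\delta+F'*S$. The part $F'*\sum_{j<6}D^{*j}$ is $O(\psi)$, so it remains to
bound $F'*S'$. Let $P_x(y)$ be the second-order Newton polynomial of
$y\mapsto S'(x-y)$ at $o$. Then
\[
(F'*S')(x)=\sum_yF'(y)\big(S'(x-y)-P_x(y)\big).
\]
By Lemma~\ref{lmm:rw}, the bracket is $O(\br y^3f_{d+1}(x))$ for $|y|\le|x|/4$.
These $y$ contribute $O(f_{d+1}(x))$. For the other $y$, the bracket is
$O(f_{d-2}(x-y)+\br y^2f_d(x))$, and they contribute $O(f_{d+2}(x))$.
\end{proof}

\subsection{Changing the domain}
The two-point function is not monotone in the domain. For example, if $\Lambda$
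is a triangle containing $x$, then $G_\Lambda(x,x)=(1+n(p\eps)^3)^{-1}$, and this
increases to $1$ when another vertex is deleted.

To compare two domains, we telescope the products that define the weights, as in
\cite{hh12}. For a walk $\eta$ with $k=|\eta|\ge1$, let
\begin{align}\label{Delta}
\Delta_{A,B}(\eta)=w_{A\cup B}(\eta^-)\,pD(\eta_k-\eta_{k-1})\,
 \big(q_{A\cup B\cup\eta^-}(\eta_k)-q_{B\cup\eta^-}(\eta_k)\big),
\end{align}
and $\mu_{A,B}(x,z)=\sum_{\eta:x\to z}|\Delta_{A,B}(\eta)|$. Then
\begin{align}\label{tele}
w_{A\cup B}(\omega)-w_B(\omega)=\sum_{\substack{\eta\circ\xi=\omega\\|\eta|\ge1}}
 \Delta_{A,B}(\eta)\,w_{B\cup\eta}(\xi).
\end{align}
It is important that the first piece $\eta^-$ is weighted in the smaller domain,
so that it avoids $A$.

\section{Main results}\label{s:main}
There is a constant $\theta_0=\theta_0(d)>0$ such that the following four theorems
hold whenever
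\begin{align}\label{small}
\theta=\frac{1+n}{(2L+1)^d}\le\theta_0.
\end{align}
This covers every fixed $n$ once $L$ is large, and it allows $n$ to be as large as
a small multiple of $L^d$.

\subsection{Results for the approach to the critical point}
\begin{shaded}
\begin{thm}\label{thm:sub}
\begin{enumerate}[(i)]
\item
Let $p\le\pc$. Along every sequence $\Lambda\uparrow\Zd$, the measures
$\mP_\Lambda$ converge weakly to the same measure $\mP$, under which all loops are
finite. Moreover, $G_\Lambda(x,y)$ converges to a limit $G(y-x)$.
\item
For $p<\pc$,
\begin{align}\label{gamma}
\chi(p):=\sum_xG(x)=\big(1+O(\theta)\big)\frac{\pc}{\pc-p}.
\end{align}
For all $\Lambda,x,j$, the $\mP_\Lambda$-probability that $x$ lies on a loop with
more than $j$ edges is at most $C\chi(p)e^{-cj/\chi(p)}$.
\item
For $\frac12\le p<\pc$,
\begin{align}\label{nu}
\xi_2(p)^2:=\frac1{\chi(p)}\sum_x|x|^2G(x)=\big(1+O(\theta)\big)\,p\sigma^2\chi(p).
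\end{align}
\end{enumerate}
\end{thm}
\end{shaded}

Thus the exponents of the susceptibility and of the correlation length of order
two are $\gamma=1$ and $\nu=1/2$.

\subsection{Results at the critical point}
\begin{shaded}
\begin{thm}\label{thm:crit}
Let $p=\pc$. Then $G(x)=(1+O(\theta))S(x)$ for all $x$. There is a constant
$K=1+O(\theta)$ such that
\begin{align}
G(x)\sim\frac{Ka_d}{\sigma^2}|x|^{2-d}\qquad(|x|\uparrow\infty).
\end{align}
Moreover, for $\|x\|_\infty>L$,
\begin{align}\label{conn}
\mP(o\leftrightarrow x)=\big(1+O(\theta)\big)\frac n2\,S(x)^2.
\end{align}
\end{thm}
\end{shaded}

By \eqref{conn} and Theorem~\ref{thm:sub}(ii), for $n>0$ the value $\pc$ is also
the smallest $p$ at which the loop length fails to have a uniformly bounded
exponential moment. The next theorem shows that it increases strictly with $n$.
Taggi \cite{t18} asked the corresponding question for nearest-neighbor lattices.

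\begin{shaded}
\begin{thm}\label{thm:mono}
If $0\le n<n'$ and $n'$ satisfies \eqref{small}, then
\begin{align}
\pc(n')-\pc(n)\asymp(n'-n)L^{-d}.
\end{align}
\end{thm}
\end{shaded}

\subsection{A bound that is uniform in the domain}
The three theorems above are consequences of a bound on
\begin{align}\label{Q}
Q(p)=\sup_{A\text{ cofinite}}\,\sup_{x,v}
 \frac{\big((\cL g_A(x,\cdot))_+,\,S(\cdot-v)\big)}{\tS(x-v)},
\end{align}
where $f_+=f\vee0$.

\begin{shaded}
\begin{thm}\label{thm:unif}
We have $1\le\pc\le1+O(\theta)$ and $\bar\chi(\pc)=\infty$. For all $p\le\pc$, we
have $Q(p)\le2$. In particular, $G_\Lambda(x,y)\le2S(y-x)$ for all finite
$\Lambda$.
\end{thm}
\end{shaded}

The reason for taking the positive part in \eqref{Q} is that $\cL g_A\le0$ on $A$.
So the boundary, however irregular, does not contribute to $Q$.

\section{Proof of the uniform bound}\label{s:proof}
We prove Theorem~\ref{thm:unif} in five steps.
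\begin{enumerate}
\item Two estimates from potential theory.
\item A bound on the attraction towards a set, and the infinite-volume weights.
\item The lace expansion and its diagrammatic bounds.
\item Improvement of the bound on $Q$.
\item Continuity in the parameters, and the conclusion.
\end{enumerate}
In Steps 1--4, we take $\theta$ small and work under the following assumption.

\begin{shaded}
\begin{ass}\label{ass}
$p\le2$ and $Q(p)\le2$.
\end{ass}
\end{shaded}

\paragraph{Step 1.}
Let $B$ be cofinite and $g=g_B(x,\cdot)$. Let $h=S*\nu$, where $\nu$ is a finite
nonnegative measure. Assumption~\ref{ass} gives $((\cL g)_+,h)\le2(D*h)(x)$. Since
$(\cL g,h)=(g,\nu)\ge0$, we obtain
\begin{align}\label{basic}
g_B(x,y)\le2\tS(y-x),&&(|\cL g|,h)\le4(D*h)(x).
\end{align}
In particular,
\begin{align}\label{step}
\bar g_B(x,y)\le2S(y-x),&&p\big(D*\bar g_B(x,\cdot)\big)(y)\lesssim\tS(y-x).
\end{align}
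Marking a vertex of $\eta$ and using \eqref{markov}, we get
\begin{align}\label{bubble}
\sum_{\eta:\eta_0=y}(|\eta|+1)\,w_B(\eta)\,pD(y-\eta_*)\lesssim(S*\tS)(o)
 \lesssim\eps.
\end{align}
Hence $\ell_B(y)\lesssim\eps$ and $q_B(y)=1-O(\theta)\ge\frac12$ for $y\notin B$.

Let $X$ be the random walk with step distribution $D$, with law $P_z$ when started
at $z$. Given any $A\subset\Zd$, let $\tau=\inf\{t\ge0:X_t\in A\}$. For
$h=S(\cdot-v)$, define
\begin{align}
h^A(z)=E_z[h(X_\tau);\tau<\infty].
\end{align}
Then $h^A\le h$, with equality on $A$, and $D*h^A\le h^A$, with equality off $A$.
The difference $h(z)-h^A(z)$ is the Green function of the walk killed on $A$,
which is symmetric in $z$ and $v$. Therefore $h^A=S*\nu$, where $\nu$ is the
hitting distribution of $A$ from $v$. So \eqref{basic} applies to $h^A$.

For $z\notin A$, define
\begin{align}\label{rho}
\rho_A(z)=E_z[S(X_\tau-z);\tau<\infty]=\sum_{m=0}^\infty P_z(X_m=z,\ \tau\le m),
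\end{align}
and set $\rho_A=0$ on $A$. Since $P_z(\tau<\infty,\,X_\tau=a)\le S(a-z)$, we have
\begin{align}\label{union}
\rho_A(z)\le\sum_{a\in A}\tS(a-z)^2.
\end{align}
This union bound is too crude for large sets $A$. For those we use the following
lemma, which exploits the fact that $g_B$ vanishes on $A$.

\begin{shaded}
\begin{lmm}\label{lmm:pot}
Let $A\subset B$ with $B$ cofinite, and let $h=S(\cdot-v)$. Then
\begin{align}
\sum_{z\in A}\big(D*\bar g_B(x,\cdot)\big)(z)\,h(z)&\lesssim(D*h^A)(x),
 \label{flux}\\
\sum_zg_B(x,z)\,\rho_A(z)\,h(z)&\lesssim
 \begin{cases}
 \eps\tS(x-v)&(\text{always}),\\
 \eps\rho_A(x)&(\text{if }v=x\notin A).
 \end{cases}\label{kato}
\end{align}
\end{lmm}
\end{shaded}

\begin{proof}
Let $g=g_B(x,\cdot)$. On $A$, we have $D*g=|\cL g|$ and $h=h^A$. So the left-hand
side of \eqref{flux} is at most $(D*h^A)(x)+(|\cL g|,h^A)$, and \eqref{flux}
follows from \eqref{basic}.

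For \eqref{kato}, fix $z\notin A$. If a closed walk from $z$ visits $A$, then
either the walk or its time reversal visits $A$ during its first half. Hence
\[
\rho_A(z)\le2\sum_{j\ge1}E_z\Big[\ind{\tau=j}\sum_{i\ge j}D^{*i}(X_\tau-z)\Big].
\]
Write $a=X_\tau$. If $|a-z|\ge|a-v|/2$, the inner sum is at most
$\tS(a-z)\lesssim h(a)$. Otherwise $|z-v|>|a-v|/2$, so that $z\ne v$ and
$h(z)\lesssim h(a)$. In this case we bound the inner sum by $C\eps j^{1-d/2}$.
Therefore
\begin{align}\label{dich}
\rho_A(z)\,h(z)\lesssim h(z)\,h^A(z)+\eps\sum_{j\ge1}j^{1-d/2}\,
 E_z[h(X_\tau);\tau=j].
\end{align}
For $j\ge1$, let $H_j(z)=E_z[h(X_\tau);j\le\tau<\infty]$, so that
$0\le H_j\le h^A$. Off $A$, we have $D*H_j=H_{j+1}$, and so
$\cL H_j(z)=E_z[h(X_\tau);\tau=j]$. Since $g$ vanishes on $A$,
\[
\sum_zg(z)\,E_z[h(X_\tau);\tau=j]=(g,\cL H_j)=(\cL g,H_j)\le4(D*h^A)(x).
\]
The series $\sum_jj^{1-d/2}$ converges because $d>4$. Thus the left-hand side of
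\eqref{kato} is bounded by a constant times
\begin{align}\label{kato2}
\eps(D*h^A)(x)+\sum_{z\notin A}\tS(z-x)\,h(z)\,h^A(z).
\end{align}
We have $(D*h^A)(z)\le\tS(z-v)$ for all $z$, and $h^A=D*h^A$ off $A$. So
\eqref{kato2} is at most $\eps\tS(x-v)+\eps(\tS*u)(x-v)\lesssim\eps\tS(x-v)$.

If $v=x\notin A$, the sum in \eqref{kato2} is at most $\eps(u*h^A)(x)$. This is
$O(\eps h^A(x))$, because $h^A=S*\nu$ and $u*S\lesssim S$. Finally,
$(D*h^A)(x)=h^A(x)=\rho_A(x)$.
\end{proof}

\paragraph{Step 2.}
We now bound the effect on $q$ of deleting a set.

\begin{shaded}
\begin{prp}\label{prp:screen}
For every $A\subset\Zd$, every cofinite $B$ and every $y\notin A$,
\begin{align}\label{screen}
|q_{A\cup B}(y)-q_B(y)|\lesssim n\rho_A(y).
\end{align}
\end{prp}
\end{shaded}

\begin{proof}
Fix $A$. Suppose that \eqref{screen} holds with a constant $C_1$ for all supersets
of some cofinite set $B'$. Consider the last factor in \eqref{Delta}, with
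$z=\eta_k$. For $z\in A$, it is at most $1$ in absolute value. For $z\notin A$, it
either vanishes or is at most $C_1n\rho_A(z)\cdot2q_{A\cup B'\cup\eta^-}(z)$.
Therefore
\begin{align}\label{mu}
\mu_{A,B'}(x,z)\le
 \begin{cases}
 p\big(D*\bar g_{A\cup B'}(x,\cdot)\big)(z)&(z\in A),\\
 2C_1n\,\rho_A(z)\,g_{A\cup B'}(x,z)&(z\notin A).
 \end{cases}
\end{align}
By Lemma~\ref{lmm:pot} with $v=x\notin A$,
\begin{align}\label{murho}
\sum_z\mu_{A,B'}(x,z)\,\tS(z-x)\lesssim(1+C_1\theta)\,\rho_A(x),
\end{align}
where the implicit constant does not depend on $C_1$.

We prove \eqref{screen} by induction on $|B^\mathrm{c}|$. There is nothing to prove
if $y\in B$, which covers $B=\Zd$. For $y\notin A\cup B$, let $B'=B\cup\{y\}$. By
\eqref{loop}, \eqref{tele} and \eqref{step},
\begin{align*}
|q_{A\cup B}(y)-q_B(y)|
&\le\frac n2\sum_{\omega:\omega_0=y}|w_{A\cup B'}(\omega)-w_{B'}(\omega)|\,
 pD(y-\omega_*)\\
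&\lesssim n\sum_z\mu_{A,B'}(y,z)\,\tS(z-y).
\end{align*}
The induction hypothesis allows us to use \eqref{murho}. This bounds the left-hand
side by $C_0(1+C_1\theta)n\rho_A(y)$, with $C_0=C_0(d)$. The induction closes if
$C_1=2C_0$ and $C_1\theta\le1$.
\end{proof}

Let $B$ now be arbitrary. For finite $\Lambda\subset\Lambda'$ with $y\in\Lambda$,
Proposition~\ref{prp:screen} and \eqref{union} give
\[
|q_{B\cup\Lambda^\mathrm{c}}(y)-q_{B\cup(\Lambda')^\mathrm{c}}(y)|
 \lesssim n\sum_{a\notin\Lambda}\tS(a-y)^2,
\]
which tends to zero as $\Lambda\uparrow\Zd$. Hence
$q_B(y)=\lim_{\Lambda\uparrow\Zd}q_{B\cup\Lambda^\mathrm{c}}(y)$ exists and does not
depend on the sequence. It is therefore covariant under translations and lattice
symmetries. We define $w_B,g_B,\bar g_B,\Delta_{A,B},\mu_{A,B}$ for arbitrary sets
by the same formulas as before. The identities \eqref{markov} and \eqref{tele}
still hold. The bound \eqref{screen} and the bound $q_B(y)=1-O(\theta)$ for
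$y\notin B$ pass to the limit. By Fatou's lemma, so do \eqref{step}, the first
bound in \eqref{basic}, and $\sum_y\bar g_B(x,y)\le\bar\chi$.

\begin{shaded}
\begin{cor}\label{cor}
For all $A,B\subset\Zd$,
\begin{align}
|q_{A\cup B}(y)-q_B(y)|&\lesssim\sum_{a\in A}u(y-a),\label{qu}\\
\mu_{A,B}(x,z)&\lesssim\tS(z-x)\sum_{a\in A}u(z-a),\label{muu}\\
\sum_{\omega:x\to y}|w_{A\cup B}(\omega)-w_B(\omega)|&\lesssim
 \sum_{a\in A}\tS(a-x)\,S(y-a).\label{wdiff}
\end{align}
If $A$ is cofinite and $h=S(\cdot-v)$, then
\begin{gather}
\sum_z\mu_{A,B}(x,z)\,h(z)\lesssim\tS(x-v),\qquad
\sum_{z\notin A}\mu_{A,B}(x,z)\,h(z)\lesssim\theta\tS(x-v),\label{muh}\\
\sum_z\mu_{A,B}(x,z)\,\tS(z-x)\lesssim\rho_A(x)\qquad(x\notin A).\label{murho2}
\end{gather}
\end{cor}
\end{shaded}

\begin{proof}
The bound \eqref{qu} is trivial for $y\in A$. Otherwise it follows from
\eqref{screen}, \eqref{union} and $n\tS^2\le\theta u$. Together with \eqref{step},
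it gives \eqref{muu}. Then \eqref{wdiff} follows from \eqref{tele} and
\eqref{three}. The bound \eqref{mu} now holds for every $B'$. If $A$ is cofinite,
so is $A\cup B$, and Lemma~\ref{lmm:pot} gives \eqref{muh} and \eqref{murho2}.
\end{proof}

\paragraph{Step 3.}
Write $\Delta_E=\Delta_{E,\vno}$, $q=q_\vno(o)$ and $\bar g(x)=\bar g_\vno(o,x)$.
Summing \eqref{tele} over $\omega$ gives
\begin{align}\label{once}
\bar g_E(x,y)=\bar g(y-x)+\sum_{\eta:\eta_0=x}\Delta_E(\eta)\,
 \bar g_\eta(\eta_*,y),
\end{align}
where walks in the argument of $\Delta$ always have at least one step. We iterate
this identity. Define
\begin{align}
R_E^{(N)}(x,z)=\sum_{\eta^1\circ\cdots\circ\eta^N:x\to z}\Delta_E(\eta^1)\,
 \Delta_{\eta^1}(\eta^2)\cdots\Delta_{\eta^{N-1}}(\eta^N),
\end{align}
where the sum is over $N$-tuples of walks. Let $\bar R_E^{(N)}$ be the same sum with
absolute values.

\begin{shaded}
\begin{lmm}\label{lmm:diag}
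For finite $E$ and $N\ge1$,
\begin{align}\label{diag}
\bar R_E^{(N)}(x,z)\le C(C\eps)^{N-1}\,\tS(z-x)\sum_{e\in E}u(z-e).
\end{align}
\end{lmm}
\end{shaded}

\begin{proof}
The case $N=1$ is \eqref{muu}. By \eqref{qu}, \eqref{markov} and \eqref{step},
\[
\sum_{\eta:x\to z'}|\Delta_E(\eta)|\,\ind{y\in\eta}\lesssim
 \tS(y-x)\,S(z'-y)\sum_{e\in E}u(z'-e).
\]
We apply the bound for $N$ to
$\bar R_E^{(N+1)}(x,z)=\sum_\eta|\Delta_E(\eta)|\bar R_\eta^{(N)}(\eta_*,z)$. It
remains to estimate
\[
\sum_{y,z'}\tS(y-x)\,S(z'-y)\,u(z'-e)\,\tS(z-z')\,u(z-y).
\]
By \eqref{three}, the three factors containing $y$ sum to
$O(\tS(z-x)S(z-z'))$. Since $S\tS=\eps u$, the whole expression is at most
$C\eps\tS(z-x)(u*u)(z-e)\lesssim\eps\tS(z-x)u(z-e)$.
\end{proof}

For finite $E$, let $R_E=\sum_{N\ge1}R_E^{(N)}$. The remainder after $N$ iterations
of \eqref{once} is at most $2\sum_z\bar R_E^{(N)}(x,z)S(y-z)$, which tends to zero.
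For cofinite $A$, only finitely many $\eta$ from $x$ have $\Delta_A(\eta)\ne0$, and
we put
\begin{align}\label{RA}
R_A(x,z)=\sum_{\eta:\eta_0=x}\Delta_A(\eta)\big(\delta_{\eta_*,z}
 +R_\eta(\eta_*,z)\big).
\end{align}
In both cases, $R_E(x,\cdot)$ is absolutely summable and
\begin{align}\label{exp}
\bar g_E(x,y)=\bar g(y-x)+\sum_zR_E(x,z)\,\bar g(y-z).
\end{align}

Let $R=R_{\{o\}}(o,\cdot)$. This function has the lattice symmetries. By
\eqref{diag} and $3d-6\ge d+4$,
\begin{align}\label{Rbd}
|R|\lesssim\tS u\lesssim\eps(\delta+f_{d+4}).
\end{align}
Define $G(x)=q\,\bar g_{\{o\}}(o,x)$. By \eqref{exp}, and by summing over the first
step of the walk,
\begin{align}\label{Geq}
G=q(\delta+R)*\bar g,&&\bar g=\delta+pD*G.
\end{align}
This gives the lace expansion
\begin{align}\label{lace}
\bar g=\delta+J*\bar g,&&J=\lambda D*(\delta+R),&&\lambda=pq.
\end{align}
Applying Lemma~\ref{lmm:dec} to a multiple of $D*R$, we obtain
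\begin{align}\label{fact}
\delta-J=m\delta+\cL(\lambda\delta+k),&&m=1-\sum_xJ(x),&&|k|\lesssim\eps\psi.
\end{align}

\paragraph{Step 4.}
\begin{shaded}
\begin{prp}\label{prp:improve}
Under Assumption~\ref{ass}, $m=0$ if $\bar\chi=\infty$. If $\bar\chi<\infty$, then
$m>0$ and
\begin{align}\label{chibar}
\frac1m=\sum_x\bar g(x)\le\bar\chi\lesssim\frac1m.
\end{align}
If $\bar\chi<\infty$ and $p\ge1$, then $p\le1+O(\theta)$ and $Q(p)\le1+O(\theta)$.
\end{prp}
\end{shaded}

\begin{proof}
Fix a cofinite $A$ and vertices $x,v$. Let $g=g_A(x,\cdot)$ and $h=S(\cdot-v)$. We
first show that
\begin{align}\label{RAbd}
\sum_z|R_A(x,z)|\,h(z)\lesssim\tS(x-v),&&
\sum_{z\notin A}|R_A(x,z)|\,h(z)\lesssim\theta\tS(x-v).
\end{align}
The term $\delta_{\eta_*,z}$ in \eqref{RA} obeys these bounds by \eqref{muh}. By
\eqref{diag} and \eqref{three}, the other term contributes at most a constant times
\[
\sum_{\eta:\eta_0=x}|\Delta_A(\eta)|\sum_{s=1}^{|\eta|}\tS(\eta_*-\eta_s)\,h(\eta_s).
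\]
The part $s=|\eta|$ is $O(\eps\tS(x-v))$, by \eqref{muh} and $\tS(o)\lesssim\eps$.
For $s<|\eta|$, split $\eta=\eta'\circ\eta''$ at time $s$. Then
$\Delta_A(\eta)=w_A(\eta')\Delta_{A,\eta'}(\eta'')$, which vanishes unless
$y=\eta_s\notin A$. We sum over $\eta''$ using \eqref{murho2}, and then over $\eta'$
using \eqref{kato}. The result is at most a constant times
\[
\sum_yg(y)\,\rho_A(y)\,h(y)\lesssim\eps\tS(x-v).
\]
This proves \eqref{RAbd}.

Next we convolve \eqref{exp}, for $E=A$, with $\delta-J$. This is legitimate, as $J$
and $R_A(x,\cdot)$ are summable and $\bar g$ is bounded. By \eqref{lace} and
\eqref{fact},
\begin{align}\label{key}
mg+\lambda\cL g=\lambda D(\cdot-x)+\lambda(D*R)(\cdot-x)-k*\cL g+R_A(x,\cdot).
\end{align}
By \eqref{Rbd}, \eqref{conv} and \eqref{basic},
\begin{align}\label{err}
\big(|D*R|(\cdot-x),h\big)+\big(|k|*|\cL g|,h\big)\lesssim
 \eps\tS(x-v)+\eps(|\cL g|,h)\lesssim\eps\tS(x-v).
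\end{align}
Also, $(D(\cdot-x),h)=\tS(x-v)$. Pairing \eqref{key} with $h$, we therefore get
$|m|(g,h)\lesssim\tS(x-v)$. Letting $|v|\uparrow\infty$ and using \eqref{Sasy} gives
$|m|\sum_zg(z)\lesssim1$, uniformly in $A$ and $x$. Since $|m|\lesssim1$, it follows
that $m\ne0$ implies $\bar\chi\lesssim1/|m|$. If $\bar\chi<\infty$, then $\bar g$ is
summable, and \eqref{lace} gives $m\sum_x\bar g(x)=1$. This proves the first two
claims.

Suppose now that $\bar\chi<\infty$ and $p\ge1$. Since $m=1-pq(1+O(\eps))>0$ and
$q=1-O(\theta)$, we have $p\le1+O(\theta)$ and $\lambda=1+O(\theta)$. On $A$, we have
$\cL g=-D*g\le0$. Off $A$, we use \eqref{key} and drop the nonnegative term $mg$.
Thus, everywhere,
\[
\lambda(\cL g)_+\le\lambda D(\cdot-x)+\lambda|D*R|(\cdot-x)+|k|*|\cL g|
 +|R_A(x,\cdot)|\,\mathbf1_{A^\mathrm{c}}.
\]
Pairing with $h$ and using \eqref{RAbd} and \eqref{err}, we conclude that
$((\cL g)_+,h)\le(1+O(\theta))\tS(x-v)$.
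\end{proof}

\paragraph{Step 5.}
Both $Q$ and $\bar\chi$ are suprema of continuous functions of $(p,n)$, so they are
lower semicontinuous. For upper semicontinuity we need exponential tails. Let
$T_j=\sum_{\eta:\eta_0=x,\,|\eta|\ge j}w_A(\eta)$. By \eqref{markov},
$T_j\le\bar\chi\,(T_j-T_{j+1})$. Hence, if $\bar\chi<\infty$,
\begin{align}\label{tail}
\sum_{\eta:\eta_0=x,\ |\eta|\ge j}w_A(\eta)\le\bar\chi\,(1-1/\bar\chi)^j,
\end{align}
uniformly in $A$ and $x$.

\begin{shaded}
\begin{lmm}\label{lmm:cont}
Suppose that Assumption~\ref{ass} holds at $(p,n)$ and that $\bar\chi<\infty$ there.
Then $\bar\chi$ is bounded in a neighborhood of $(p,n)$, and $Q$ is continuous at
$p$.
\end{lmm}
\end{shaded}

\begin{proof}
Let primes denote quantities at $(p',n')$, and let $s=|\log(p'/p)|+|n'-n|$. We claim
that, for $s$ small enough,
\begin{align}\label{stab}
|\log q'_A(y)-\log q_A(y)|\le s
\end{align}
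for all cofinite $A$ and $y\notin A$. We use induction on $|A^\mathrm{c}|$. By the
induction hypothesis, the ratio of the primed to the unprimed summand in $\ell_A(y)$
lies between $e^{-2s(|\eta|+1)}$ and $e^{2s(|\eta|+1)}$. By \eqref{bubble} and
\eqref{tail},
\[
|\ell'_A(y)-\ell_A(y)|\le C\eps s+Ms^2,
\]
where $M$ and the required smallness of $s$ depend on $\bar\chi(p)$ but not on $A$ or
$y$. So $|n'\ell'_A(y)-n\ell_A(y)|\le C\theta s+(n+1)Ms^2\le s$ for small $s$, and
\eqref{stab} follows from \eqref{loop}.

By \eqref{stab}, $|w'_A(\eta)-w_A(\eta)|\le(e^{2s|\eta|}-1)w_A(\eta)$. Together with
\eqref{tail}, this shows that
\[
\sup_{A,x}\sum_{\eta:\eta_0=x}(1+|\eta|)^{d-2}\,|w'_A(\eta)-w_A(\eta)|
 \xrightarrow[s\downarrow0]{}0.
\]
Both claims follow, since $S(z-v)\lesssim\eps^{-1}\br{z-x}^{d-2}\tS(x-v)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:unif}]
Since $q_A\le1$, we have $g_A(x,\cdot)\le pD(\cdot-x)+pD*g_A(x,\cdot)$. Hence
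$Q(p)\le1$ and $\bar\chi(p)\le(1-p)^{-1}$ for $p<1$. Let
\[
p_*=\sup\{p\le2:Q(p')\le2\text{ and }\bar\chi(p')<\infty\text{ for all }p'<p\}\ge1.
\]
By lower semicontinuity, $Q(p_*)\le2$. Suppose that $\bar\chi(p_*)<\infty$. Then
Proposition~\ref{prp:improve} gives $p_*<2$ and $Q(p_*)<2$, and Lemma~\ref{lmm:cont}
contradicts the definition of $p_*$. So $\bar\chi(p_*)=\infty$ and $p_*=\pc$. The
upper bound on $\pc$ follows from Proposition~\ref{prp:improve} for $p<\pc$. The
bound on $G_\Lambda$ follows from \eqref{Gg} and \eqref{step}.
\end{proof}

\section{Application to the critical behavior}\label{s:appl}
By Theorem~\ref{thm:unif}, Steps 1--4 apply for all $p\le\pc$. We write $w=w_\vno$ and
$\chi_0=\sum_x\bar g(x)$. For $p<\pc$, by \eqref{Geq} and \eqref{chibar},
\begin{align}\label{chis}
\chi=\big(1+O(\theta)\big)\chi_0,&&\bar\chi\asymp\chi_0.
\end{align}

\subsection{Proof of Theorem~\ref{thm:sub}}
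\paragraph{The infinite-volume limit.}
Take $A=\Lambda^\mathrm{c}$ and $B=\{x\}$ in \eqref{wdiff}. The right-hand side tends
to zero as $\Lambda\uparrow\Zd$, because $S$ is square-summable. By \eqref{Gg},
$G_\Lambda(x,y)$ converges to $G(y-x)$, with $G$ as in \eqref{Geq}.

Next, consider the event that a given finite family of disjoint loops is present and
a given finite set of other vertices is unvisited. Its $\mP_\Lambda$-probability is
the weight of these loops times a finite product of factors
$q_{B\cup\Lambda^\mathrm{c}}(y)$, so it converges. Moreover, $w_{A\cup B}(\eta)=0$ if
$\eta$ meets $A$. So \eqref{loop} and \eqref{wdiff} give, for $y\notin A$,
\[
\mP_\Lambda(y\text{ lies on a loop that meets }A)\lesssim n\sum_{a\in A}\tS(a-y)^2.
\]
Taking for $A$ the complement of a large box, we see that the loop through each vertex
is tight. Therefore the joint law of the loops through any finite set converges. This
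proves (i).

\paragraph{The susceptibility.}
For cofinite $A$ and $y\notin A$, differentiate \eqref{loop} and use \eqref{bubble}.
If $|p\partial_p\log q|\le M$ in all smaller domains, then
$|p\partial_p\log q_A(y)|\lesssim\theta(1+M)$. By induction,
$|p\partial_p\log q_A(y)|\lesssim\theta$. Hence
\begin{align}\label{dp}
p\,\partial_pw_A(\eta)=\big(1+O(\theta)\big)\,|\eta|\,w_A(\eta).
\end{align}
Integrate the logarithmic form of \eqref{dp} and let $A^\mathrm{c}\uparrow\Zd$. This
shows that $w(\eta)$ is nondecreasing and locally Lipschitz in $p\in(0,\pc]$, and that
it obeys \eqref{dp} almost everywhere.

In the following sums, $\eta_0=o$. By \eqref{markov},
\[
\sum_\eta|\eta|\,w(\eta)=\sum_{|\eta|\ge1}w(\eta)\sum_y\bar g_\eta(\eta_*,y).
\]
For $p<\pc$, by \eqref{once}, \eqref{muu} and \eqref{chis}, the inner sum equals
$\chi_0\big(1+O(\sum_{e\in\eta}\tS(e-\eta_*))\big)$. Furthermore,
\[
\sum_{|\eta|\ge1}w(\eta)\sum_{e\in\eta}\tS(e-\eta_*)\lesssim(\chi_0-1)\,(S*\tS)(o)
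 \lesssim\eps(\chi_0-1).
\]
Therefore
\begin{align}\label{length}
\sum_\eta|\eta|\,w(\eta)=\big(1+O(\eps)\big)\,\chi_0(\chi_0-1).
\end{align}
Let $\Phi=-\log(1-1/\chi_0)$. By \eqref{dp} and \eqref{length},
$p\,\partial_p\Phi=-(1+O(\theta))$ almost everywhere. At $\pc$ we have $m=0$, by
Theorem~\ref{thm:unif} and Proposition~\ref{prp:improve}. So $\chi_0(\pc)=\infty$, by
\eqref{lace}. By monotone convergence, $\Phi\to0$ as $p\uparrow\pc$. Integration gives
\begin{align}\label{Phi}
\Phi(p)=\big(1+O(\theta)\big)\log(\pc/p).
\end{align}
For $r\in(0,1)$ and $a>0$, the ratio $(1-r^a)/(1-r)$ lies between $1$ and $a$. So
\eqref{Phi} and \eqref{chis} imply \eqref{gamma}. The tail bound on the loop length
follows from \eqref{loop}, \eqref{tail} and \eqref{chis}. This proves (ii).

\paragraph{The correlation length.}
The second moment of $\bar g$ is finite, by \eqref{tail} and Fatou's lemma. By
\eqref{lace}, symmetry and \eqref{Rbd},
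\[
\frac1{\chi_0}\sum_x|x|^2\bar g(x)=\chi_0\sum_x|x|^2J(x)
 =\big(1+O(\eps)\big)\lambda\sigma^2\chi_0.
\]
By \eqref{Geq} and \eqref{Rbd}, $\xi_2^2$ differs from this by $O(\eps\sigma^2)$. This
proves (iii).\qed

\subsection{Proof of Theorem~\ref{thm:crit}}
At $\pc$, we have $m=0$ and $\lambda=1+O(\theta)$. By \eqref{lace} and \eqref{fact},
\[
(\lambda\delta+k)*\cL\bar g=\delta.
\]
Since $|k|\lesssim\eps\psi$ and $\psi*\psi\lesssim\psi$, the Neumann series gives a
convolution inverse $b$ of $\lambda\delta+k$, with $|b-\delta|\lesssim\theta\psi$. Thus
$\cL\bar g=b$. The function $\bar g-b*S$ is annihilated by $\cL$ and vanishes at
infinity, so it is zero by the maximum principle. By \eqref{Geq},
\begin{align}
G=t*S,&&t=q(\delta+R)*b,&&|t-\delta|\lesssim\theta\psi.
\end{align}
Now $\psi*S\lesssim S$ gives $G=(1+O(\theta))S$.

For the asymptotics, fix $L$ and $n$. The terms $|y|>|x|/2$ in $\sum_yt(y)S(x-y)$
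contribute at most a constant times $|x|^{1-d}$. For the other terms, we use
\eqref{Sasy} and dominated convergence. Hence $G(x)/S(x)\to K:=\sum_yt(y)$.

Finally, let $\|x\|_\infty>L$. An oriented loop through $o$ and $x$ consists of a walk
$\eta:o\to x$ followed by a walk $\xi:x\to o$. The loop is present with
$\mP$-probability $n\,w(\eta)\,w_\eta(\xi)$, and this product vanishes for pairs that
do not form a loop. Since all loops are finite,
\[
\mP(o\leftrightarrow x)=\frac n2\sum_{\eta:o\to x}w(\eta)\,g_\eta(x,o).
\]
If we replace $g_\eta(x,o)$ by $\bar g(x)$, the sum becomes
$\bar g(x)^2=(1+O(\theta))S(x)^2$. By \eqref{wdiff}, the error in the sum is at most a
constant times
\begin{align*}
\sum_a\tS(a-x)\,S(a)\sum_{\eta:o\to x}w(\eta)\ind{a\in\eta}
&\lesssim\sum_a\tS(a-x)\,S(a)\,\tS(a)\,S(x-a)\\
&=\eps^2(u*u)(x)\lesssim\eps S(x)^2.
\end{align*}
This proves \eqref{conn}.\qed

\subsection{Proof of Theorem~\ref{thm:mono}}
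Let $\frac12\le p<\pc(n)$. For cofinite $A$ and $y\notin A$, by \eqref{loop},
\[
-\partial_n\log q_A(y)=q_A(y)\big(\ell_A(y)+n\,\partial_n\ell_A(y)\big).
\]
As in the proof of \eqref{dp}, induction and \eqref{bubble} give
$|\partial_n\log q_A(y)|\lesssim\eps$, and then
$|\partial_n\ell_A(y)|\lesssim\eps^2$. Therefore
\[
-\partial_n\log q_A(y)=\ell_A(y)+O(\theta\eps).
\]
We know that $\ell_A(y)\lesssim\eps$. For a lower bound, we count the triangles through
$y$ in the cube $y+\{0,\dots,L\}^d$. There are at least $c\eps^{-2}$ of them, each vertex
of $A$ lies on $O(\eps^{-1})$ of them, and each one that avoids $A$ contributes at least
$c\eps^3$. Hence
\[
\ell_A(y)\ge c\eps-C\eps^2\,\#\{a\in A:\|a-y\|_\infty\le L\}.
\]
We apply these bounds along a walk $\eta$, integrate in $n$, and pass to the
infinite-volume limit as before. This is possible on a neighborhood of $n$, because
Lemma~\ref{lmm:cont} and compactness of $[\frac12,p]$ show that the condition
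$p<\pc(n)$ is open in $n$. For almost every $n$ and every $\eta$ with $w(\eta)>0$, we
get
\[
c\eps|\eta|-C\sum_{1\le s<t\le|\eta|}\tS(\eta_t-\eta_s)^2
 \le-\partial_n\log w(\eta)\le C\eps|\eta|.
\]
By \eqref{markov} and \eqref{chis},
\[
\sum_\eta w(\eta)\sum_{1\le s<t\le|\eta|}\tS(\eta_t-\eta_s)^2
 \lesssim(\chi_0-1)\,\bar\chi\sum_z\tS(z)^3\lesssim\eps^2\chi_0(\chi_0-1).
\]
Together with \eqref{length}, this gives $-\partial_n\chi_0\asymp\eps\chi_0(\chi_0-1)$.
Equivalently,
\begin{align}\label{dn}
\partial_n\Phi\asymp\eps\qquad\text{for almost every $n$ with }p<\pc(n).
\end{align}

We claim that $p<\pc(t)$ for all $t\in[n,n']$. Otherwise, by openness, there is a
smallest $n_1\in(n,n']$ with $p\ge\pc(n_1)$. For $t\in[n,n_1)$ and $p'\le p$, by
\eqref{chis}, \eqref{dp} and \eqref{dn},
\[
\bar\chi(p',t)\lesssim\chi_0(p',t)\le\chi_0(p,t)\le\chi_0(p,n).
\]
By lower semicontinuity, $\bar\chi(p',n_1)<\infty$ for all $p'\le p$. This contradicts
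$\bar\chi(\pc(n_1),n_1)=\infty$, and the claim follows.

We can therefore integrate \eqref{dn} to obtain
$\Phi(p,n')-\Phi(p,n)\asymp\eps(n'-n)$. Letting $p\uparrow\pc(n)$ and using \eqref{Phi},
we conclude that
\[
\log\frac{\pc(n')}{\pc(n)}\asymp\eps(n'-n).
\]
Both critical points lie in $[1,2]$, so this proves the theorem.\qed

\begin{thebibliography}{99}
\bibitem{bt19}V. Betz and L. Taggi. Scaling limit of a self-avoiding walk interacting
with spatial random permutations. arXiv:1612.07234.
\bibitem{bhk18}E. Bolthausen, R. van der Hofstad and G. Kozma. Lace expansion for
dummies. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} \textbf{54} (2018).
\bibitem{bhh21}D. Brydges, T. Helmuth and M. Holmes. The continuous-time lace expansion.
\emph{Comm. Pure Appl. Math.} \textbf{74} (2021).
\bibitem{bs85}D. Brydges and T. Spencer. Self-avoiding walk in 5 or more dimensions.
\emph{Comm. Math. Phys.} \textbf{97} (1985).
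\bibitem{cs15}L.-C. Chen and A. Sakai. Critical two-point functions for long-range
statistical-mechanical models in high dimensions. \emph{Ann. Probab.} \textbf{43} (2015).
\bibitem{dmns81}E. Domany, D. Mukamel, B. Nienhuis and A. Schwimmer. Duality relations
and equivalences for models with $O(N)$ and cubic symmetry. \emph{Nucl. Phys. B}
\textbf{190} (1981).
\bibitem{dmps26}H. Duminil-Copin, A. Markar, R. Panis and G. Slade. A random walk
approach to high-dimensional critical phenomena. arXiv:2605.21438.
\bibitem{hh19}A. Hammond and T. Helmuth. Self-attracting self-avoiding walk.
arXiv:1712.07673.
\bibitem{hhs03}T. Hara, R. van der Hofstad and G. Slade. Critical two-point functions and
the lace expansion for spread-out high-dimensional percolation and related models.
\emph{Ann. Probab.} \textbf{31} (2003).
\bibitem{hs92}T. Hara and G. Slade. Self-avoiding walk in five or more dimensions. I. The
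critical behaviour. \emph{Comm. Math. Phys.} \textbf{147} (1992).
\bibitem{h16}T. Helmuth. Loop-weighted walk. arXiv:1410.3119.
\bibitem{hh12}R. van der Hofstad and M. Holmes. An expansion for self-interacting random
walks. arXiv:0706.0614.
\bibitem{ktw26}A. Klippel, L. Taggi and W. Wu. Dimer model and random lattice
permutations with general weights. arXiv:2609.29671.
\bibitem{ll10}G.F. Lawler and V. Limic. \emph{Random Walk: A Modern Introduction}.
Cambridge University Press (2010).
\bibitem{ls23}Y. Liu and G. Slade. Gaussian deconvolution and the lace expansion for
spread-out models. arXiv:2310.07640.
\bibitem{ps19}R. Peled and Y. Spinka. Lectures on the spin and loop $O(n)$ models.
arXiv:1708.00058.
\bibitem{qt23}A. Quitmann and L. Taggi. Macroscopic loops in the Bose gas, Spin $O(N)$
and related models. arXiv:2201.04047.
\bibitem{s07}A. Sakai. Lace expansion for the Ising model. \emph{Comm. Math. Phys.}
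\textbf{272} (2007).
\bibitem{s22}A. Sakai. Correct bounds on the Ising lace-expansion coefficients.
arXiv:2003.09856.
\bibitem{t18}L. Taggi. Shifted critical threshold in the loop $O(n)$ model at arbitrary
small $n$. arXiv:1806.09360.
\bibitem{u02}D. Ueltschi. A self-avoiding walk with attractive interactions.
arXiv:math/0202248.
\end{thebibliography}

\end{document}
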